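# Stationary solutions of the stochastically forced isothermal Euler equations without damping or viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an inviscid isothermal gas in a closed tube, driven by a force that is white in time and of arbitrary size. We construct entropy solutions whose total variation has moments bounded uniformly in time, and we obtain a statistically stationary solution. It has no vacuum, and its shocks dissipate all the injected energy. The construction uses the frozen-flux generalized Riemann solver of Hong and LeFloch. The main new ingredient is a decay estimate for solutions of arbitrarily large variation.

## 1. Introduction

We study

$$d\rho+(\rho v)_x\,dt=0,\qquad d(\rho v)+(\rho v^2+\rho)_x\,dt=\rho\,dB,\qquad B=\sum_k\sigma_k(x)\beta_k(t),\tag{1}$$

on $0<x<1$, with $v=0$ at both ends. The $\beta_k$ are independent Brownian motions. The length, sound speed and total mass are scaled to 1.

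### 1.1 Previous results

For scalar conservation laws, shocks alone can balance a random force: invariant measures were constructed by E, Khanin, Mazel and Sinai [10] and by Debussche and Vovelle [9].

For the one-dimensional Euler system with pressure $\rho^\gamma$, $\gamma>1$, Berthelin and Vovelle [2] constructed martingale entropy solutions (see also [4]). They raised the question of an invariant measure and gave numerical evidence for one. Kuan, Tawri and Trivisa [15] constructed stationary solutions on the torus when a **linear damping** is added, and left the undamped case as an open problem. The long-time results of [8] also use damping. For the isothermal gas, invariant measures are known in the presence of **viscosity** [5].

On the deterministic side, Nishida [17] constructed large BV solutions of the isothermal system. With a force, his method gives bounds that grow in time [18]. For general systems, the time-uniform BV bounds of [7, 13] require small data and a dissipative or integrable source. Glimm and Lax [12] proved that the variation of periodic solutions decays like $1/t$ when the oscillation is small. For large isothermal data, decay is known on the line [1], and in $L^1$ without a rate in the periodic case [11].

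We solve the undamped problem for the isothermal gas in a closed tube.

### 1.2 Solutions

Extend $\rho$ evenly and $v$ oddly to $\mathbb T=\mathbb R/2\mathbb Z$. This encodes the walls. Put
$$\ell=\ln\rho,\qquad u=(\ell,v),\qquad \mathrm{TV}(u)=\mathrm{TV}_{\mathbb T}\,\ell+\mathrm{TV}_{\mathbb T}\,v .$$
We always assume $\int_0^1\rho=1$, so that $\|\ell\|_\infty+\|v\|_\infty\le \mathrm{TV}(u)$. In particular, finite variation excludes vacuum.

Let $\mathcal X=\{Z\in C^2[0,1]:Z(0)=Z(1)=0\}$, with the $C^2$ norm $\|\cdot\|$. Its elements are extended oddly. Let $B\in C([0,\infty);\mathcal X)$ with $B(0)=0$. For a fixed $\zeta\in\mathcal X$, put
$$Z=B-\zeta,\qquad w=v-Z,\qquad \eta=\tfrac12\rho w^2+\rho\ln\rho .$$
An *entropy solution driven by $B$* is a function $u\in C([0,\infty);L^1)$, with $\mathrm{TV}(u(t))$ locally bounded, such that in distributions on $(0,\infty)\times\mathbb T$
$$\begin{aligned}
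\rho_t+(\rho w+Z\rho)_x&=0,\\
(\rho w)_t+(\rho w^2+\rho+Z\rho w)_x&=-\rho(w+Z)Z_x,\\
\eta_t+((\eta+\rho)w+Z\eta)_x&=-\rho\,(1+w(w+Z))Z_x-\mu
\end{aligned}\tag{2}$$
for some measure $\mu\ge0$. Neither this property nor $\mu$ depends on $\zeta$. Indeed, replacing $w$ by $w+\zeta$ adds $\zeta\rho$ to $\rho w$ and $\zeta\rho w+\frac12\zeta^2\rho$ to $\eta$, and the balance laws for these terms follow from the first two equations.

A *martingale solution* is a random pair $(u,B)$ such that $B$ is distributed as in (1), $u$ is almost surely an entropy solution driven by $B$, and

**(N)** for every $t$, the process $B(t+\cdot)-B(t)$ is independent of $(u,B)|_{[0,t]}$.

Take $\zeta=0$. When tested against $C^1$ functions of $x$, both $\rho$ and $\rho w$ are locally Lipschitz in time. Apply Itô's product rule to $\rho v=\rho w+\rho B$ and to the energy $\mathcal E=\frac12\rho v^2+\rho\ln\rho=\eta+\rho wB+\frac12\rho B^2$. This gives (1) and
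$$d\mathcal E+((\mathcal E+\rho)v)_x\,dt=\rho v\,dB+\tfrac12\rho\sum_k\sigma_k^2\,dt-\mu .\tag{3}$$

### 1.3 Results

**Theorem 1.** Let $\sigma_k\in\mathcal X$ with $\sum_k\|\sigma_k\|<\infty$. There are $\theta,M>0$, depending only on $(\sigma_k)$, for which the following hold.

(a) Every $u_0$ with $\mathrm{TV}(u_0)<\infty$ is the initial value of a martingale solution such that
$$\mathbb E\exp\Big(\theta\sup_{n\le t\le n+1}\mathrm{TV}(u(t))^{1/2}\Big)\le M+2^{-n}M(u_0),\qquad n=0,1,\dots,$$
where $M(u_0)<\infty$.

(b) There is a **stationary** martingale solution: the law of $(u(s+\cdot),B(s+\cdot)-B(s))$ does not depend on $s\ge0$. It satisfies $\mathbb E\exp(\theta\sup_{[0,1]}\mathrm{TV}(u)^{1/2})\le 2M$.

(c) For this solution, $\mu$ is concentrated on the jump set of $u$, and
$$\mathbb E\,\mu((0,1]\times\mathbb T)=\tfrac12\sum_k\mathbb E\int_{\mathbb T}\rho\,\sigma_k^2\,dx .$$
This is positive unless the noise vanishes.

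Theorem 1 follows from a pathwise estimate. Let $Q_n(B)$ be the supremum of $\kappa^2k$ over all $0<\kappa\le1$ and all families of $k$ non-overlapping intervals $[s,t]\subset[n,n+1]$ with $\|B(t)-B(s)\|\ge\kappa$.

**Theorem 2.** There are absolute constants $0<c_0\le1\le C_0$ with the following property. Suppose that $\mathrm{TV}(u_0)$ and all $Q_n(B)$ are finite, and set
$$Y_0=C_0(1+\mathrm{TV}(u_0))^{1/2},\qquad Y_{n+1}=Y_n-c_0\ln Y_n+C_0(1+Q_n).$$
Then there is an entropy solution driven by $B$, with initial value $u_0$, such that
$$\mathrm{TV}(u(t))^{1/2}\le C_0(Y_n+Q_n)\qquad(n\le t\le n+1).\tag{4}$$
If $B=0$, then also $\mathrm{TV}(u(t))\le C_0/t$ for all $t\ge Y_0$.

The last assertion is a Glimm–Lax decay law for large data. For a deterministic force $f=B_t$ with $\sup_t\|f\|\le Q$, we have $Q_n\le Q$. Then (4) gives $\limsup_{t\to\infty}\mathrm{TV}(u(t))\le e^{C(1+Q)}$, whatever the data.

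We do not prove uniqueness, and the case $\gamma>1$ remains open. The walls cannot simply be dropped. On a torus the total momentum $P$ satisfies $\mathbb EP(t)^2=\mathbb EP(0)^2+\sum_k\int_0^t\mathbb E(\int\rho\sigma_k)^2$. This rules out stationary solutions of finite mean energy as soon as one $\sigma_k$ is positive.

### 1.4 Method

The first two equations of (2) have the form $U_t+f(t,x,U)_x=g$, with $f=f_0(U)+Z(t,x)U$. Hong and LeFloch [13] treat such systems by freezing $(t,x)$ in the flux, measuring waves in the frozen Riemann problem, and correcting the states by $\Delta t\,q$, where $q=g-\partial_xf$.

Time derivatives of $f$ enter their estimates only through $\partial_tD_U^2f$. Here this term vanishes, although $f$ is not differentiable in time. The frozen problem is the unforced one translated at speed $Z$. In the variables $(\ell,w)$,
$$q=-Z_x\,(1,\;w+Z).\tag{5}$$

We use this solver in a front tracking scheme with states on a lattice, as in [3, 6]. The smallness hypotheses of [13] fail, and we replace them by decay. The noise increases a version $F$ of Nishida's functional at a rate of at most order $\sqrt F$. We show that wave interactions decrease it at a rate of at least order $\sqrt F\ln F$. The proof starts from the spreading of rarefactions, as in [12], measured with Lax's integrating factor [16], which here is $\sqrt\rho$.

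**Conventions.** The letters $C,c$ denote absolute positive constants. In Sections 2–5 we fix $u_0$, $B$ and a finite time horizon. The symbol $O(\cdot)$ and the required smallness of $\varepsilon$ may depend on these.

## 2. The scheme

Let $1/h$ be a large integer and let $\varepsilon=h^2$. Write $z=\sqrt\rho=e^{\ell/2}$.

### 2.1 Fronts

In the $(\ell,w)$-plane put $r_1=\varepsilon(-1,1)$ and $r_2=\varepsilon(1,1)$. For $i\in\{1,2\}$, let $i'$ be the other index. Define $\delta$ by
$$\delta(\sinh a+a)=\sinh a-a\qquad(a\ge0).$$
Then $\delta'=(\cosh a-1)/(\cosh a+1)$. Hence $\delta$ is convex and superadditive, $\delta(s)\le Cs^3$, and
$$1-\delta'(s)\ge\frac1{1+s}.\tag{6}$$
Put $d(m)=\delta(m\varepsilon)/\varepsilon$.

An admissible 1-shock of the unforced system has jump $(2a,-2\sinh a)$ and speed $w_--e^a=w_+-e^{-a}$. The 2-shocks are the mirror images. So the exact $i$-shocks have jumps $-mr_i-d(m)r_{i'}$ with $m>0$.

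We use two kinds of fronts.

- An *$i$-rarefaction* has jump $r_i$.
- An *$i$-shock* has an integer label $(m,D)$ with $m\ge1$, $D\ge0$ and $\xi:=d(m)-D\in[0,2)$. Its jump is $-mr_i-Dr_{i'}$, and its *strength* is $m\varepsilon$. Note that $D<m$. A *unit shock* has label $(1,0)$.

With $[\cdot]$ denoting the jump, fronts move with the speeds
$$\frac{[(w+1)z]}{[z]}\quad\text{(1-fronts)},\qquad \frac{[(w-1)z]}{[z]}\quad\text{(2-fronts)}.\tag{7}$$
For a 1-rarefaction this speed is
$$w_-+1-\frac{\varepsilon}{e^{\varepsilon/2}-1}=w_--1+\frac\varepsilon2+O(\varepsilon^2)=w_+-1-\frac\varepsilon2+O(\varepsilon^2).\tag{8}$$

For an exact shock, (7) gives the exact speed, because $2\sinh a/(1-e^{-a})=e^a+1$. For a shock front of strength $s$, we have $\varepsilon\xi\le\min(2\varepsilon,Cs^3)\le C\varepsilon^{2/3}s$. So, for bounded strengths, its jump and speed differ from those of an exact shock by $O(\varepsilon^{2/3}s)$ and $O(\varepsilon^{2/3})$ respectively.

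For small $\varepsilon$, it follows that 1-fronts are slower than both adjacent values of $w$, and 2-fronts are faster. The difference is at most $C(1+s)$.

### 2.2 Local operations

A *configuration* is a finite ordered list of fronts at positions $0\le x_1\le\dots\le x_p\le1$, together with the states before, between and after them. The first and last states have $w=0$.

We extend the configuration to $\mathbb R$ by reflection and periodicity. Reflection exchanges the two families. **All counts and sums over fronts are taken per period of this extension.**

The following operations act on neighbours in the list that occupy the same position.

- **Crossing.** A 2-front followed by a 1-front exchange places and keep their jumps. At a wall, a front crosses its own mirror image in this way, and so is reflected.
- **Absorption.** An $i$-shock $(m,D)$ and an $i$-rarefaction become the shock $(m-1,D)$ if $D\le d(m-1)$. Otherwise they become $(m-1,D-1)$ and *emit* a unit $i'$-shock. The label $(0,0)$ means that no front remains.
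- **Merging.** Two $i$-shocks $(m,D)$ and $(m',D')$ become $(m+m',D+D'+k)$ and *emit* $k$ rarefactions of family $i'$. Here $k\ge0$ is the least integer that makes the new $\xi$ smaller than 2.

Emitted fronts are placed next to the shock. Each operation preserves the total jump and produces valid labels.

We apply the operations one at a time, leftmost in $[0,1]$ first, until none applies. Fronts sharing a position then have strictly increasing speeds, and the motion continues. Two neighbouring rarefactions of one family move apart, as does a 1-front followed by a 2-front. So the operations cover every collision.

### 2.3 The functional

Set
$$F=\varepsilon\sum_{\text{shocks}}(m+\chi),\qquad \chi=(1-\xi)_+\mathbf 1_{D\ge1}.$$
The correction $\chi$ makes every absorption dissipative in spite of the rounding.

Let $R$ be $\varepsilon$ times the number of rarefactions, and let $W=\max|w|$ over all states. The jumps of $w$ sum to zero, so $R=\varepsilon\sum(m+D)$. Since $\chi\le D<m$ and $w$ is odd,
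$$F\le R\le2F,\qquad \mathrm{TV}\,\ell\le2F,\qquad \mathrm{TV}\,w\le4F,\qquad W\le F.\tag{9}$$
Every shock has strength at most $\min(F,2W)$.

**Lemma 3.** Crossings and mergings do not increase $F$. An absorption by a shock of strength $s$ decreases $F$ by at least $\varepsilon/(1+s)$.

*Proof.* Crossings change no label.

In a merging, $m$ is additive. If $k\ge1$, the new $\xi$ is at least 1, so the new $\chi$ vanishes. If $k=0$, the new $\xi$ is at least the sum of the old ones, and the new $D$ is positive only if an old one is. So the new $\chi$ is at most the sum of the old ones.

In an absorption, let $p=d(m)-d(m-1)\le\delta'(s)$. Without emission, $m$ drops by 1 and $\chi$ rises by at most $p$. With emission, we have $\xi<p$, the sum of the $m$'s is unchanged, and $\chi$ goes from $1-\xi$ to at most $p-\xi$. In both cases $F$ drops by at least $\varepsilon(1-p)$. Now apply (6). ∎

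### 2.4 Source steps

For a right-continuous $g\in BV(0,1)$, define a step function $\hat g$ as follows. Start from a nearest point of $2\varepsilon\mathbb Z$ to $g(0)$. Keep this value until it differs from $g$ by at least $2\varepsilon$, then round again, and so on. Between two roundings $g$ varies by at least $\varepsilon$. Hence
$$|\hat g-g|\le2\varepsilon,\qquad \|\hat g\|_\infty+\mathrm{TV}\,\hat g\le C(\|g\|_\infty+\mathrm{TV}\,g).\tag{10}$$

To *add* a vector function $g$ to a configuration, we add $\hat g$, taken componentwise, to the states. Each jump of $\hat g$ is an integer combination of $r_1$ and $r_2$. So are the jumps at the two ends that are needed to keep $w=0$ there. We realize each of these jumps by *inserting* a block of rarefactions and unit shocks.

The *input* of this addition is $\varepsilon$ times the number of inserted fronts, plus the sup norms of the two components of $\hat g$. By (10), it is at most $C(\|g\|_\infty+\mathrm{TV}\,g)$.

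We start with $\zeta=0$ and add $u_0$ to the zero configuration. Thus $F(0)\le C\,\mathrm{TV}(u_0)$. Put
$$G_n=(1+F(n))^{1/2}.$$
At each time $t\in h\mathbb N\cap(n,n+1]$ we do the following, with $Z=B(t)-\zeta$.

1. Add $hq$, with $q$ given by (5). Then move each front from $x$ to $x+hZ(x)$.
2. If $\|Z\|\ge1/G_n$ or $t=n+1$, *reset*: add $(0,Z)$ and replace $\zeta$ by $B(t)$.
3. Perform the local operations.

Step 1 is the Hong–LeFloch solver. Step 2 keeps $Z$ small. The approximate solution is $u^\varepsilon=(\ell,\,w+B-\zeta)$.

### 2.5 Epochs

For a time interval $J$ define:

- $\mathrm{In}(J)$, the total input;
- $\mathrm{Abs}(J)$, which is $\varepsilon$ times the number of absorptions;
- $\mathrm{Loss}(J)$, the sum of $\varepsilon/(1+s)$ over the absorptions, with $s$ as in Lemma 3;
- $\mathrm{Act}(J)$, which is $\varepsilon$ times the number of fronts absorbed, emitted or inserted.

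Time is divided into *epochs*, the first starting at 0. Each epoch begins with a *cleaning*. As long as the list in $[0,1]$ contains a rarefaction and a shock of the same family at distance at most $h$, we move the rarefaction next to the shock, shifting the states in between by its jump. We let it be absorbed, and then perform the local operations.

Let $F_0$ be the value of $F$ after the cleaning. The epoch ends at the first instant at which, after all operations, the activity $\mathrm{Act}$ since the cleaning exceeds $F_0/4$. The next epoch begins at that instant.

## 3. Growth and convergence

Bounds on $F$ over a time interval always include the intermediate stages within one instant.

Only the insertion of a unit shock increases $F$, and it does so by $\varepsilon$. By Lemma 3,
$$F(t)+\mathrm{Loss}(s,t]\le F(s)+\mathrm{In}(s,t].\tag{11}$$
Emitted shocks contribute at most $\mathrm{Abs}$ to $\mathrm{Act}$. Emitted rarefactions contribute at most $\mathrm{Abs}+\sup R$. Therefore
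$$\mathrm{Abs}(J)\le(1+\sup_JF)\,\mathrm{Loss}(J),\qquad \mathrm{Act}(J)\le3\,\mathrm{Abs}(J)+2\sup_JF+\mathrm{In}(J).\tag{12}$$

**Lemma 4.** For small $\varepsilon$, the scheme is defined up to the time horizon, $\|Z\|\le2$, and
$$\sup_{[n,n+1]}(1+F)\le G_n^2+C(1+Q_n)G_n,\qquad \mathrm{In}(n,n+1]\le C(1+Q_n)G_n.\tag{13}$$

*Proof.* By induction on $n$, we may assume that $G=G_n$ is bounded independently of $\varepsilon$. For small $h$, uniform continuity of $B$ gives $\|Z\|\le2/G$ on $(n,n+1]$.

Each step 1 therefore has input at most $Ch(1+F)/G$. Each reset has input at most $C/G$, and there are at most $1+Q_nG^2$ resets. By (11) and Gronwall's lemma,
$$1+F\le e^{C/G}\big(G^2+C(1+Q_n)G\big).$$
Since $G\ge1$, this gives the first bound in (13). Summing the inputs gives the second.

By (11) and (12), only finitely many fronts are ever created. So there are finitely many absorptions and mergings. Speeds are bounded, and a given pair of fronts on $\mathbb R$ crosses at most once. So there are finitely many crossings. ∎

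**Lemma 5.** Every sequence $\varepsilon\to0$ has a subsequence along which $u^\varepsilon$ converges in $L^1$, locally uniformly in time. Every limit is an entropy solution with initial value $u_0$.

*Proof.* By (9) and (13), the variation and the speeds are bounded. Consider the function $(\ell,w-\zeta)$ in $L^1$. A step 1 changes it by $O(h)$. A reset changes it by $O(\varepsilon)$, and there are $O(1)$ resets. All cleanings together change it by $O(h\,\mathrm{Abs})=O(h)$.

So it changes by $O(|t-s|+h)$ between times $s$ and $t$. In particular, $\ell$ is bounded. Helly's theorem and the Arzelà–Ascoli argument give compactness, with limits that are continuous in time.

Let $\Phi(\ell,w)$ be $\rho$, $\rho w$ or $\eta$, and let $\varphi\ge0$ be a test function. By §2.1, each front satisfies the Rankine–Hugoniot relations and the entropy inequality of the unforced system, up to an error of $O(\varepsilon^{2/3})$ times its jump. The motion of the fronts therefore produces the terms of (2) that do not contain $Z$, with total error $O(\varepsilon^{2/3})$.

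Cleanings contribute $O(h)$. By a change of variables, a step 1 changes $\int\Phi\varphi\,dx$ by
$$h\int\big(\Phi\,(Z\varphi)_x+\varphi\,\nabla\Phi\cdot q\big)\,dx+O(h^2).$$
For the three choices of $\Phi$, the quantity $\Phi Z_x+\nabla\Phi\cdot q$ equals
$$0,\qquad -\rho(w+Z)Z_x,\qquad -\rho(1+w(w+Z))Z_x .$$
So the sums over the steps converge to the remaining terms of (2).

Pass to a further subsequence along which the reset times converge. Between consecutive limiting times, (2) holds with the limiting $\zeta$, and hence with $\zeta=0$. By continuity in $L^1$, it holds across these finitely many times. ∎

Every limit conserves mass. Hence $\int_0^1\rho^\varepsilon\to1$ uniformly up to the time horizon, and for small $\varepsilon$ all states satisfy
$$|\ell|\le2F+1.\tag{14}$$

## 4. Estimates inside an epoch

Let $V>0$. Throughout this section, $J$ is a compact interval in the interior of one epoch, and
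$$V/2\le F\le2V\ \text{ on }J,\qquad\text{and either }|J|\le1\text{ or }B=0 .$$
The required smallness of $\varepsilon$ may also depend on a positive lower bound for $V$.

Inside the epoch, $F\le\frac54F_0$ and $F\ge R/2\ge\frac38F_0$. Thus $\frac25V\le F_0\le6V$.

A *gap* is a pair of 1-rarefactions that are consecutive among the 1-fronts throughout the interior of the epoch. We count the gaps.

After the cleaning there are at least $F_0/(2\varepsilon)$ rarefactions of family 1. For at most $2/h+2$ of them, the next 1-front is a shock. At most $F_0/(8\varepsilon)$ fronts of family 1 are later absorbed, emitted or inserted, and each spoils at most two pairs. Hence the number $N$ of gaps per period satisfies
$$N\varepsilon\ge F_0/4-2h-2\varepsilon\ge V/11.\tag{15}$$

Number the gaps $[X_j,\bar X_j]$, $j\in\mathbb Z$, from left to right, so that $X_{j+N}=X_j+2$. Let $\ell_j,w_j,z_j$ refer to the state just to the left of $X_j$. With $t_0=\min J$, put
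$$y_j(t)=\int_{X_j}^{\bar X_j}z\,dx,\qquad I_j(t)=\int_{t_0}^tz_j(s)\,ds .$$

A gap contains only 2-fronts. By (7), these satisfy the jump relation of $z_t+((w-1)z)_x=0$ exactly. So only the two endpoints contribute to $\dot y_j$. By (8), both contributions are positive, and
$$\dot y_j\ge\tfrac\varepsilon3z_j .$$
Local operations do not change $y_j$. A source step multiplies it by at least $e^{-Ch}$, and does nothing if $B=0$. Hence
$$y_j(t)\ge c\,\varepsilon I_j(t).\tag{16}$$

**Lemma 6 (spreading).** Let $|J|=3\tau$. Let $\langle\cdot\rangle_1$ and $\langle\cdot\rangle_3$ denote time averages over the first and last thirds of $J$. Then
$$V\tau\le C+C\max_j\big(\langle\ell_j\rangle_3-\langle\ell_j\rangle_1\big)_+ .$$

*Proof.* Let $\Lambda$ and $\bar\ell$ be the means of $\ln y_j$ and $\ell_j$ over $1\le j\le N$.

The lengths of these gaps sum to at most 2. The maxima of $|\ell-\ell_j|$ over the gaps sum to at most $\mathrm{TV}\,\ell\le4V$. So the geometric mean of the ratios $y_j/z_j$ is at most $(2/N)e^{2V/N}\le3/N$. This gives
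$$\Lambda\le\tfrac12\bar\ell+\ln(3/N),\qquad \dot\Lambda\ge\frac\varepsilon{3N}\sum_{j=1}^N\frac{z_j}{y_j}\ge\frac{N\varepsilon}9,$$
where the second bound uses the arithmetic–geometric mean inequality. The source steps lower $\Lambda$ by at most $C$ in total.

By (16) and Jensen's inequality, $\Lambda(t_0+\tau)\ge\ln(c\varepsilon\tau)+\frac12\langle\bar\ell\rangle_1$. Integrate the bound on $\dot\Lambda$ and average over the last third of $J$. We obtain
$$\tfrac12\big(\langle\bar\ell\rangle_3-\langle\bar\ell\rangle_1\big)\ge N\varepsilon\tau/9+\ln(cN\varepsilon\tau).$$
Either $N\varepsilon\tau\le1/c$, or the logarithm is positive. In both cases (15) gives the claim. ∎

Speeds can be of order $V$. Nevertheless, during $J$ a wave can cross the tube only a bounded number of times.

**Lemma 7 (bounded displacement).** If $V\ge1$ and $|J|\le1$, then during $J$ every front stays in an interval of $\mathbb R$ of length $C$.

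*Proof.* Within an epoch the 1-fronts keep their order. So each stays between two consecutive translates of $X_0$. The 2-fronts are their mirror images. It therefore suffices to treat $X_0$.

A 1-front never passes a wall from left to right, so it moves to the right by at most 1. Up to the time $s=t_0+1/V$ it moves by at most $C$, because speeds are at most $CV$. We may thus assume $s\in J$.

Renumber the gaps so that $0<X_0(s)\le2$. Suppose that $X_0(t)<-2L$ for some later $t\in J$ and some integer $L\ge1$. We must show that $L\le C$.

Let $0\le j,k\le NL$. Then $X_j+X_k$ is positive at time $s$ and negative at time $t$. So the 1-front $X_j$ crosses the 2-front $-X_k$ at some time $t_{jk}\in[s,t]$. By symmetry, $t_{jk}=t_{kj}$. Put $I_{jk}=I_j(t_{jk})$. By (14),
$$e^{-CV}\le I_{jk}\le e^{CV}.\tag{17}$$

Let $k<NL$. At time $t_{jk}$, the front $X_j$ enters the mirror gap $[-\bar X_k,-X_k]$ from the right. It leaves this gap no later than $t_{j,k+1}$. During the passage, the integral
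$$P=\int_{-\bar X_k}^{X_j}z\,dx$$
goes from $y_k(t_{jk})$ to 0.

The interval of integration contains only 1-fronts. By (7), these conserve $z$ with flux $(w+1)z$. By (8) and its mirror image, the left endpoint contributes positively to $\dot P$, and the right endpoint contributes at least $-2z_j$. A source step multiplies $P$ by at least $e^{-Ch}$. Hence $y_k(t_{jk})\le C(I_{j,k+1}-I_{jk})$. With (16), this gives
$$I_{j,k+1}-I_{jk}\ge c_1\varepsilon\,I_{kj}$$
for an absolute constant $c_1>0$.

Let $M_p=\min\{I_{jk}:p\le j,k\le NL\}$ and $b=\lceil e/(c_1\varepsilon)\rceil$. Summing the last inequality over $k$ yields
$$M_{p+b}\ge c_1\varepsilon bM_p\ge eM_p\qquad(p+b\le NL).$$
By (17), $\lfloor NL/b\rfloor\le CV$. By (15), $L\le C$. ∎

**Lemma 8.** Suppose that $V\ge1$, $|J|\le1$ and $\mathrm{In}(J)\le\sqrt V$. Then, with an absolute constant $C_1$,
$$|J|\le C_1V^{-1/2},\qquad \int_JW^3\,dt\le CV^2 .$$

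*Proof.* Let $X$ be any 1-rarefaction that exists during part of $J$, and let $(\ell_X,w_X)$ be its left state. This state changes only in three ways.

- When $X$ crosses a 2-rarefaction, it changes by $-\varepsilon(1,1)$.
- When $X$ crosses a 2-shock, it changes by $\varepsilon(m-D,m+D)$.
- Source steps change it by at most $\sqrt V$ in total.

Moreover, $\dot X=w_X-1+O(\varepsilon)$, and each source step moves $X$ by at most $2h$. By Lemma 7,
$$\Big|\int_a^bw_X\,dt\Big|\le C\tag{18}$$
on every interval $[a,b]\subset J$ on which $X$ exists.

*The length of $J$.* Crossings never increase $\ell_X-w_X$. With $|J|=3\tau$, (18) therefore gives
$$\langle\ell_j\rangle_3-\langle\ell_j\rangle_1\le\langle w_j\rangle_3-\langle w_j\rangle_1+\sqrt V\le C/\tau+\sqrt V .$$
By Lemma 6, $V\tau\le C(\sqrt V+1/\tau)$. Hence $\tau\le CV^{-1/2}$.

*The velocity.* At most $(2F_0+F_0/4)/\varepsilon\le CV/\varepsilon$ rarefactions per period exist at some time in $J$. By Lemma 7, at most $C$ translates of each can meet $X$. So the negative variation of $w_X$ in time is at most $CV$. Since $|w_X|\le2V$, its total variation is also at most $CV$.

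Let $\Psi$ be the primitive of $w_X$ that vanishes at the first time in $J$ at which $X$ exists. By (18), $|\Psi|\le C$. Hence
$$\int w_X^2\,dt=\big[w_X\Psi\big]-\int\Psi\,dw_X\le CV .$$
Summing over all 1-rarefactions gives $\int_J\varepsilon\sum_Xw_X^2\,dt\le CV^2$.

At a fixed time, $w$ passes from $-W$ to $W$ as $x$ goes around $\mathbb T$. It increases only at rarefactions, in steps of $\varepsilon$. By the symmetry between the families, $\varepsilon\sum_Xw_X^2\ge cW^3$ whenever $W\ge1$. The second estimate follows. ∎

## 5. Decay, and proof of Theorem 2

A strong shock can absorb rarefactions of total size $V$ while lowering $F$ only by a bounded amount. Lemma 8 shows that such a shock cannot stay strong. Its decay produces a logarithmic loss.

**Proposition 9.** There are absolute constants $K$ and $V_*\ge K^2$ with the following property. Let $V\ge V_*$, and let $J$ be a time interval of length $KV^{-1/2}$. If $V/2\le F\le2V$ on $J$ and $\mathrm{In}(J)\le\sqrt V$, then
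$$\mathrm{Loss}(J)\ge\tfrac1{10}\ln V .$$

*Proof.* Take $K=250\,C_1$, and suppose that $\mathrm{Loss}(J)<\frac1{10}\ln V$. Every epoch contained in $J$ has activity greater than $V/8$.

*There is a strong shock in the first half of $J$.* By Lemma 8, each epoch meets $J$ in an interval of length at most $C_1V^{-1/2}$. So the first half of $J$ contains at least 100 complete epochs, and its activity exceeds $12V$. By (12), $\mathrm{Abs}\ge2V$ on this half.

Let $S$ be the largest strength of a shock that absorbs a rarefaction during this half. Then $\mathrm{Loss}(J)\ge2V/(1+S)$, and so
$$1+S\ge V/\ln V .$$

*All shocks are much weaker at some time in the second half.* By (12), $\mathrm{Act}(J)\le CV\ln V$. So $J$ meets at most $C\ln V$ epochs, and Lemma 8 gives $\int_JW^3\le CV^2\ln V$. Hence $W^3\le CV^{5/2}\ln V$ at some time $t_*$ in the second half of $J$. If $V_*$ is large, every shock at time $t_*$ has strength at most $2W\le V^{6/7}-2$.

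*Conclusion.* Follow the shock of strength $S$ through its mergings, until time $t_*$ or until it disappears. Its label $m$ decreases only by absorptions, one unit at a time. It therefore absorbs a rarefaction at every strength $m\varepsilon\in(V^{6/7}-2,\,S]$. Thus
$$\mathrm{Loss}(J)\ge\sum_m\frac{\varepsilon}{1+m\varepsilon}\ge\ln\frac{1+S}{V^{6/7}}\ge\tfrac17\ln V-\ln\ln V .$$
For large $V_*$ this is a contradiction. ∎

**Proof of Theorem 2.** We claim that, for some absolute $c_0\in(0,1]$,
$$G_{n+1}\le G_n-c_0\ln G_n+C(1+Q_n).\tag{19}$$
Write $G=G_n$. By (13), $G_{n+1}\le G+C(1+Q_n)$. This proves (19) if $G$ is below an absolute constant, or if $1+Q_n\ge\ln G$.

So assume that $G$ is large and $1+Q_n<\ln G$. Put $V=G^2$. By (13), $F\le2V$ on $[n,n+1]$, and $\mathrm{In}(n,n+1]\le CG\ln G$. We show that
$$\mathrm{Loss}(n,n+1]\ge cG\ln G.\tag{20}$$

If $F$ falls below $V/2$ during $(n,n+1]$, then the loss is at least $G^2/2-1$ by (11), and (20) holds.

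Otherwise, choose $\lfloor G/K\rfloor$ disjoint subintervals of length $K/G$. At most $C\ln G$ of them have input greater than $G$. Proposition 9 applies to all the others, and this gives (20).

By (11), (13) and (20),
$$G_{n+1}^2\le G^2+C(1+Q_n)G-cG\ln G .$$
Since $\sqrt{G^2+x}\le G+x/(2G)$, inequality (19) follows.

The map $y\mapsto y-c_0\ln y$ is nondecreasing on $[1,\infty)$. So $G_n\le Y_n$ for all $n$, provided $C_0$ is large. By (9), $\mathrm{TV}(u^\varepsilon)\le6F+C\|Z\|$. By (13) and lower semicontinuity of the variation, **every** limit in Lemma 5 satisfies (4).

Now let $B=0$. Then $Z=0$, there is no input after time 0, and $F$ is nonincreasing. By (19), there are an absolute constant $F_*\ge1$ and a time $T_0\le C(1+\mathrm{TV}(u_0))^{1/2}$ such that $F(T_0)\le F_*$.

Fix $V\le F_*$, and consider the time interval on which $V/2\le F\le V$. By Lemma 6 and (14), each epoch meets it in a set of length at most $C/V$. By (11) and (12), the activity in its interior is at most $CV$, so it meets at most $C$ epochs. Its length is therefore at most $C/V$.

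Apply this with $V=F_*,F_*/2,F_*/4,\dots$ For each fixed $k$ and small $\varepsilon$, we get $F(t)\le2^{-k}F_*$ when $t\ge T_0+C2^k$. In the limit, $\mathrm{TV}(u(t))\le C/(t-T_0)$ for $t>T_0$. This proves the last assertion. ∎

## 6. Proof of Theorem 1

**Step 1: moments.** The variables $Q_n$ are independent and identically distributed. We show that they have exponential tails. We may assume that the noise is not zero.

Consider the successive times at which $B$ has moved a distance $2^{-j}$ in $\mathcal X$ from its value at the previous such time. Let $\nu_j$ be the number of these times in $(0,1]$. If $\|B(t)-B(s)\|\ge2^{1-j}$, then $(s,t]$ contains one of them. Hence
$$Q_0\le16\sup_{j\ge1}4^{-j}\nu_j .$$
By the strong Markov property and scaling, the waiting times are independent copies of $4^{-j}T$, where $T>0$ is the exit time from the unit ball. Write $\mathbb Ee^{-T}=e^{-b}$, with $b>0$. Markov's inequality gives
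$$\mathbb P(4^{-j}\nu_j\ge\lambda)\le\exp\big(-4^j(b\lambda-1)\big).$$
Summing over $j$ gives exponential tails. So $a:=\mathbb Ee^{\theta_1C_0(1+Q_0)}$ is finite for some $\theta_1>0$.

Since $Y_n$ is independent of $Q_n$,
$$\mathbb Ee^{\theta_1Y_{n+1}}=a\,\mathbb E\big[Y_n^{-\theta_1c_0}e^{\theta_1Y_n}\big]\le\tfrac12\mathbb Ee^{\theta_1Y_n}+M_1,$$
where $M_1$ depends only on the noise. Thus $\mathbb Ee^{\theta_1Y_n}\le2M_1+2^{-n}e^{\theta_1Y_0}$. Any random solution that obeys (4) therefore satisfies the bound in (a), with $\theta=\theta_1/C_0$.

**Step 2: a martingale solution.** Take $h=1/k$. The scheme is a non-anticipating Borel function of $B$. To define it for every path, we freeze it as soon as $\|Z\|>2$, or as soon as $F$ becomes too large for the speed estimates of §2.1. By Lemma 4, for almost every path and every horizon this does not happen when $k$ is large.

Let $u_k(t)$ be the average of $u^\varepsilon$ over $[t-h,t]$, where $u^\varepsilon$ is extended as a constant to negative times. Then $u_k$ is non-anticipating and takes values in the Polish space $C([0,\infty);L^1)$. By Lemma 5, for almost every $B$ the sets
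$$\mathcal K_k(B)=\overline{\{u_i(B):i\ge k\}}$$
are compact. Their intersection consists of entropy solutions that start from $u_0$ and satisfy (4).

Fix $\alpha>0$. By Lusin's theorem, there is a compact set of paths, of probability at least $1-\alpha$, on which all the maps $\mathcal K_k$ are continuous for the Hausdorff metric. The graph of $\mathcal K_k$ over this set is compact. For every $i\ge k$, it contains $(u_i,B)$ with probability at least $1-\alpha$.

So the laws of $(u_i,B)$ are tight, and any weak limit is concentrated on pairs with $u\in\bigcap_k\mathcal K_k(B)$. Property (N) passes to weak limits. This proves (a).

**Step 3: stationarity.** We use the Krylov–Bogoliubov argument on path space, as in [14]. Take a solution from (a), and let $P_s$ be the law of $(u(s+\cdot),B(s+\cdot)-B(s))$. Since (2) does not depend on $\zeta$, each $P_s$ is the law of a martingale solution. So is the average
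$$\bar P_T=\frac1T\int_0^TP_s\,ds .$$
Indeed, the future increments of $B$ have the same law under every $P_s$, so (N) is preserved by averaging.

By (2) with $\zeta=0$, the pair $(\rho,\rho w)$ is Lipschitz from $[0,n]$ into $L^1$. The Lipschitz constant depends only on $\sup_{[0,n]}\mathrm{TV}(u)$ and $\sup_{[0,n]}\|B\|$.

Fix a compact set of paths and numbers $A_n$. By the theorems of Helly and Arzelà–Ascoli, the set of pairs $(u,B)$ such that $B$ lies in this set, $u$ is an entropy solution driven by $B$, and $\sup_{[0,n]}\mathrm{TV}(u)\le A_n$ for all $n$, is compact. By (a), such sets carry probability arbitrarily close to 1 under $\bar P_T$, uniformly in $T$.

Hence a subsequence of $\bar P_T$ converges as $T\to\infty$, and the limit is the law of a martingale solution. A shift by $s$ changes $\bar P_T$ by at most $2s/T$ in total variation, so the limit is stationary. The moment bound follows from (a) by lower semicontinuity. This proves (b).

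**Step 4: dissipation.** The pair $(\rho,\rho w)$ has locally bounded variation in $(t,x)$, and $Z$ and $Z_x$ are continuous. By Vol'pert's chain rule [19], away from the jump set the third equation of (2) follows from the first two with $\mu=0$. So $\mu$ is concentrated on the jump set.

Because the mass is fixed,
$$\Big|\int_{\mathbb T}\mathcal E\,dx\Big|\le C(1+\mathrm{TV}(u)^2),\qquad \Big|\int_{\mathbb T}\rho v\sigma_k\,dx\Big|\le2\|\sigma_k\|\,\mathrm{TV}(u).$$
Integrate (3) over $(0,1]\times\mathbb T$ and take expectations. By (b), the stochastic integral has mean zero, and the mean energies at times 0 and 1 are finite and equal. This proves (c). ∎
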